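\documentclass[11pt]{amsart}
\usepackage[a4paper,margin=2.8cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{notation}[theorem]{Notation}
\newcommand{\ZZ}{\mathbf Z}
\newcommand{\QQ}{\mathbf Q}
\newcommand{\RR}{\mathbf R}
\newcommand{\CC}{\mathbf C}
\newcommand{\DD}{\mathbf D}
\newcommand{\OO}{\mathcal O}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cU}{\mathcal U}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cZ}{\mathcal Z}
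\newcommand{\wh}{\widehat}
\newcommand{\adeg}{\widehat{\deg}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\supp}{supp}

\title{A non-abelian Katz--Lang theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 14G40, 14H30; Secondary 05C48}

\begin{document}

\begin{abstract}
Let $\cX$ be a normal arithmetic scheme over $\ZZ$ with a section. Its \'etale fundamental group has finite abelianization, but was recently shown to be infinite in general. We prove that it always has property $(\tau)$ with respect to the topological fundamental group of $\cX(\CC)$: the Cayley graphs of all its finite quotients are uniformly expanding. In particular, every quotient with amenable monodromy is finite. The proof rests on an energy inequality for finite covers, deduced from the arithmetic Hodge index theorem. We also obtain a logarithmic spectral gap for \'etale covers of a projective variety in which a rational point splits, and a finiteness criterion for arithmetic surfaces which goes beyond the pseudoconcave range.
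\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The subject of this article is the size of the \'etale fundamental group of a scheme over a ring of integers. Let $K\subset\CC$ be a number field, let $\cX$ be an arithmetic scheme over $\OO_K$ with generic fibre $X$ (see \S\ref{sss:schemes}), and let $P\in\cX(\OO_K)$. Put
\[
\Pi(\cX,P)=\pi_1(\cX)\big/\langle\!\langle P_*\pi_1(\Spec\OO_K)\rangle\!\rangle ,\qquad \Gamma=\pi_1^{\mathrm{top}}(X(\CC),P).
\]
The first group classifies the finite \'etale covers of $\cX$ that split over $P$. For $K=\QQ$ it is $\pi_1(\cX)$, by Minkowski's theorem. When $\cX$ is normal, the finitely generated group $\Gamma$ has dense image in it. We ask which finite quotients of $\Gamma$ arise in this way. We first recall what is known, and why finiteness is too much to expect.

\subsection{Finiteness theorems for arithmetic fundamental groups}

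Katz and Lang \cite{KL} proved that $\Pi(\cX,P)$ has finite abelianization when $\cX$ is smooth. They proved the same for the group that classifies the \'etale covers of $X$ in which the point $P$ splits completely. The latter group was later studied by Frey, Kani and V\"olklein \cite{FKV} as the \emph{$K$-rational geometric fundamental group}.

Non-abelian finiteness theorems have required a positivity assumption. Ihara \cite{Ih} studied when the inverse image of a horizontal divisor in a finite cover of an arithmetic surface is connected, and applied this to fundamental groups. Bost \cite{Bo} obtained general connectedness and Lefschetz theorems from the arithmetic Hodge index theorem. Bost and Charles \cite{BC}, transposing work of Nori \cite{No}, proved that $\pi_1(\cX)$ is finite for a surface over $\ZZ$ with a section whose normal bundle is positive for the metric defined by a holomorphic disc.

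Some assumption is necessary. Using the Golod--Shafarevich theorem, Chenal \cite[Theorem 6.1]{Ch} and Keller and Pagano \cite{KP} constructed regular proper surfaces over $\ZZ$ with a section and with infinite fundamental group. The $\QQ$-rational geometric fundamental group of a curve can be infinite as well \cite[Theorem 1.2]{KP}. On the positive side, Steklov \cite{St} proved that open subgroups of arithmetic fundamental groups still have finite abelianization. This is a statement about virtually abelian quotients. For instance, it does not rule out a tower whose monodromy is an infinite torsion group of subexponential growth.

\subsection{From finiteness to expansion}

We formulate what is left of the finiteness problem as follows.

\begin{question}\label{q:main}
Is there a form of the Katz--Lang theorem which constrains \emph{all} finite quotients of $\Pi(\cX,P)$, with no positivity assumption? In particular, must a quotient be finite if the image of $\Gamma$ in it is amenable?
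\end{question}

We answer both parts affirmatively. The natural setting is Ihara's, in which covers may ramify arbitrarily along the closed fibres.

\begin{definition}\label{def:arith}
A \emph{cover} of $\cX$ is a finite morphism $f\colon\cY\to\cX$ whose generic fibre $Y$ is geometrically connected and \'etale over $X$. Its \emph{fibre} is the finite transitive $\Gamma$-set $F\subset Y(\CC)$ of points above $P$. A function $a\colon F\to\RR$ is \emph{arithmetic} if it is induced by a locally constant function on the scheme $f^{-1}(P)$.
\end{definition}

\begin{example}\label{ex:intro}\leavevmode
\begin{enumerate}
\item If $f$ is \'etale and split over $P$, then $f^{-1}(P)$ is a disjoint union of sections, and every function on $F$ is arithmetic.
\item If $f$ is the $n$-th power map of $\mathbf G_{m,\ZZ}$ and $P=1$, then $f^{-1}(P)=\mu_n$ is connected. Only the constants are arithmetic.
\end{enumerate}
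\end{example}

Fix a finite generating set $\Sigma$ of $\Gamma$, and write
\[
\|a\|^2=\sum_{y\in F}a(y)^2,\qquad E(a)=\sum_{s\in\Sigma}\|sa-a\|^2 .
\]

\begin{theorem}[Theorem \ref{thm:gap}]\label{thm:A}
There is a constant $c>0$, depending only on $(\cX,P,\Sigma)$, such that
\[
E(a)\ge c\,\|a\|^2
\]
for every cover of $\cX$ and every arithmetic function $a$ of sum zero on its fibre.
\end{theorem}

So $f^{-1}(P)$ may be disconnected, but any way of separating it cuts the monodromy graph along many edges. In Example \ref{ex:intro}(2) this graph is a cycle, which shows that the inequality fails for arbitrary functions.

For a nontrivial finite quotient $G$ of $\Gamma$, let $\lambda(G)$ be the minimum of $E(a)/\|a\|^2$ over all nonzero functions of sum zero on $G$. This is the spectral gap of the Cayley graph. The next statement answers Question \ref{q:main}.

\begin{theorem}[Corollaries \ref{cor:tau} and \ref{cor:amenable}]\label{thm:B}
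Let $\cX$ be normal. Then $\lambda(G)\ge c$ for every nontrivial finite quotient $G$ of $\Pi(\cX,P)$. Every profinite quotient of $\Pi(\cX,P)$ in which $\Gamma$ has amenable image is finite.
\end{theorem}

In the terminology of \cite{Lu}, the group $\Gamma$ has property $(\tau)$ with respect to the split \'etale covers of $\cX$. In particular the towers of \cite{Ch,KP} are expanders. If no integral model is given, we lose only a logarithm.

\begin{theorem}[Theorem \ref{thm:rational}]\label{thm:C}
Let $X$ be a smooth projective geometrically connected variety over $K$ and let $P\in X(K)$. There is $c>0$ such that every nontrivial finite quotient $G$ of the $K$-rational geometric fundamental group of $(X,P)$ satisfies $\lambda(G)\ge c/\log|G|$.
\end{theorem}

\begin{remark}
We do not know whether the logarithm in Theorem \ref{thm:C} can be removed. Our results also do not exclude infinite semisimple $p$-adic analytic quotients, since such groups can have property $(\tau)$. Questions of Fontaine--Mazur type thus remain open.
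\end{remark}

\subsection{An application to finiteness}

The gap that we obtain grows with the degree of the normal bundle of $P$, and large covers cannot expand better than the universal cover. This gives a finiteness criterion.

Let $\cX$ be a regular arithmetic surface over $\ZZ$ with a section $P$. Suppose that the universal cover of $X(\CC)$ is the unit disc, $u\colon(\DD,0)\to(X(\CC),P)$, and regard $\Gamma$ as its group of deck transformations. Identify the completion of $\cX$ along $P$ with $\operatorname{Spf}\ZZ[[x]]$, and set
\begin{equation}\label{eq:rho}
\kappa_P=\log|(x\circ u)'(0)|,\qquad
\rho_P=\sup_{b}\ \sum_{\gamma\ne\delta}b_\gamma b_\delta\log\frac1{|\gamma^{-1}\delta(0)|}.
\end{equation}
Here $b$ runs over the finitely supported functions $\Gamma\to\RR_{\ge0}$ with $\sum b_\gamma^2=1$. Note that $\rho_P>0$.

\begin{theorem}[Theorem \ref{thm:finite}]\label{thm:D}
If $\kappa_P+\rho_P>0$, then $\pi_1(\cX)$ is finite.
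\end{theorem}

The case $\kappa_P>0$ is due to Bost and Charles \cite[\S9.3]{BC}. For $\Spec\ZZ[x,(1-N^2x^2)^{-1}]$ with the section $x=0$, the condition $\kappa_P>0$ means $N\le4$, whereas Theorem \ref{thm:D} applies for all $N\le30$ (Example \ref{ex:30}).

\subsection{Structure of the article}

Section \ref{s:energy} contains the energy inequality and the construction of test functions. Deriving connectedness from the Hodge index theorem is a classical idea, and its arithmetic form is Bost's \cite{Bo}. What is new here is that we weight all the components of $f^{-1}(P)$ at once and read the result as a Poincar\'e inequality. Theorem \ref{thm:A} is proved in \S\ref{s:gap}, and its consequences are drawn in \S\ref{s:cons}. Theorems \ref{thm:C} and \ref{thm:D} are proved in \S\ref{s:rational} and \S\ref{s:finite}.

\subsection{Notation and conventions}

\subsubsection{Schemes}\label{sss:schemes}
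An \emph{arithmetic scheme} is a separated flat $\OO_K$-scheme of finite type whose generic fibre is smooth, quasi-projective, geometrically connected and of positive dimension. Complex points are taken with respect to the fixed embedding $K\subset\CC$, unless another embedding $\sigma$ is named. We use resolution of singularities for excellent surfaces \cite{Lip}. We also use that a regular proper arithmetic surface is projective, and that its sections lie in the smooth locus \cite[\S8.3, \S9.1]{Liu}.

\subsubsection{Energies}
If $\gamma\in\Gamma$ is a word of length $m$ in $\Sigma\cup\Sigma^{-1}$, the triangle inequality gives
\begin{equation}\label{eq:word}
\|\gamma a-a\|^2\le m^2E(a).
\end{equation}
For a real function $\phi$ on a Riemann surface we put $\cE(\phi)=\frac1{2\pi}\int|\nabla\phi|^2$. This does not depend on the choice of a conformal metric.

\subsubsection{Arithmetic divisors}
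Let $\cZ$ be a regular projective arithmetic surface over $\OO_K$, with generic fibre $Z$. An arithmetic divisor $\wh D=(D,g)$ is a divisor $D$ together with a function $g$ on $\coprod_\sigma Z_\sigma(\CC)$, invariant under complex conjugation, such that $\|1_D\|=e^{-g}$ defines a smooth metric on $\OO(D)$. Let $\OO(\wh D)$ be this hermitian line bundle and $c_1(\wh D)$ its curvature form. The intersection pairing is symmetric and bilinear, and is given by
\begin{equation}\label{eq:pairing}
\wh D\cdot(D',g')=\adeg\bigl(\OO(\wh D)\,|\,D'\bigr)+\sum_{\sigma\colon K\to\CC}\int_{Z_\sigma(\CC)}g'\,c_1(\wh D).
\end{equation}
In particular, for a smooth function $\phi=(\phi_\sigma)$,
\begin{equation}\label{eq:vertical}
\wh D\cdot(0,\phi)=\sum_\sigma\int\phi_\sigma\,c_1(\wh D),\qquad (0,\phi)^2=-\sum_\sigma\cE(\phi_\sigma).
\end{equation}
We need the following form of the Hodge index theorem of Faltings \cite{Fa} and Hriljac \cite{Hr}; see also \cite[\S5]{Bo}. It allows arbitrary smooth metrics and arbitrary vertical components.

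\begin{theorem}\label{thm:hodge}
If $\wh D$ is a real linear combination of arithmetic divisors on $\cZ$ and has degree zero on $Z$, then $\wh D^2\le0$.
\end{theorem}

\section{An energy inequality for arithmetic surfaces}\label{s:energy}

Throughout this section, $\cX$ is an open subscheme of a regular projective arithmetic surface $\cC$ over $\OO_K$, and $P\in\cX(\OO_K)$.

\subsection{The inequality}

\begin{notation}\label{not:green}
For each $\sigma$ choose an open disc $B_\sigma\subset X_\sigma(\CC)$ around $P$, relatively compact in a larger disc. Choose an arithmetic divisor $\wh P=(P,g)$ on $\cC$ such that $g$ has compact support in $\coprod B_\sigma$. All choices are compatible with complex conjugation. For the fixed embedding, let $B$ be the disc and $\mu$ the curvature form of $\wh P$. Then $\mu$ is supported in $B$ and $\int\mu=1$. Put $\epsilon=1$ if $K\subset\RR$ and $\epsilon=2$ otherwise, and let
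\[
\kappa=\wh P^2/\epsilon .
\]
For a cover $f$, the set $f^{-1}(B)$ is a disjoint union of discs $B_y$, $y\in F$, each mapping isomorphically to $B$. Given $a\colon F\to\RR$, let $\mu_a$ be the form equal to $a(y)f^*\mu$ on $B_y$ and to zero elsewhere.
\end{notation}

\begin{proposition}\label{prop:energy}
Let $f\colon\cY\to\cX$ be a cover, and let $a$ be an arithmetic function of sum zero on its fibre. Every compactly supported Lipschitz function $\phi\colon Y(\CC)\to\RR$ satisfies
\[
\kappa\|a\|^2+2\int\phi\,\mu_a\le\cE(\phi).
\]
\end{proposition}

\begin{proof}
By approximation we may assume that $\phi$ is smooth. Let $\cZ$ be a resolution of the normalization of $\cC$ in $K(Y)$, with its map $\pi\colon\cZ\to\cC$. Since $f$ is finite, the map $\pi^{-1}(\cX)\to\cX$ factors through $\cY$. Write
\[
\pi^*P=\sum_jD_j,
\]
where the $D_j$ are effective divisors supported on the distinct connected components of $\pi^{-1}(P)$. The function $a$ takes a constant value $a_j$ on $D_j(\CC)\subset F$. If $d_j=|D_j(\CC)|$, then $d_j$ is the generic degree of $D_j$, and
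\[
\sum_ja_jd_j=0,\qquad\sum_ja_j^2d_j=\|a\|^2 .
\]

\textbf{Step 1.} We compute the intersection numbers of the pieces. For each $\sigma$, the set $\pi^{-1}(B_\sigma)$ is a disjoint union of discs. Let $g_j$ be equal to $g\circ\pi$ on the discs that meet $D_j$, and to zero elsewhere. Then $\wh D_j=(D_j,g_j)$ is an arithmetic divisor, and $\sum_j\wh D_j=\pi^*\wh P$.

For $j\ne k$, the divisors $D_j,D_k$ are disjoint and so are the supports of $g_j,g_k$. Hence $\wh D_j\cdot\wh D_k=0$ by \eqref{eq:pairing}, and therefore $\wh D_j^2=\pi^*\wh P\cdot\wh D_j$. The vertical components of $D_j$ map to closed points of $P$, so $\pi_*D_j=d_jP$. By \eqref{eq:pairing} and the projection formula,
\[
\wh D_j^2=d_j\,\adeg\bigl(\OO(\wh P)\,|\,P\bigr)+d_j\sum_\sigma\int g\,c_1(\wh P)=d_j\wh P^2 .
\]
Thus $\wh D=\sum_ja_j\wh D_j$ has generic degree zero, and $\wh D^2=\epsilon\kappa\|a\|^2$. Its curvature form at the fixed embedding is $\mu_a$.

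\textbf{Step 2.} We change the metric by $\phi$, which we extend by zero to $Z(\CC)$. If $K\subset\RR$, then $\mu_a$ is invariant under complex conjugation as a measure. Averaging $\phi$ with its conjugate preserves $\int\phi\,\mu_a$ and does not increase $\cE(\phi)$, so we may assume that $\phi$ is invariant. If $K\not\subset\RR$, we transport $\phi$ to the conjugate embedding. In both cases we take the zero function at all other embeddings. Theorem \ref{thm:hodge} and \eqref{eq:vertical} give
\[
0\ge\bigl(\wh D+(0,\phi)\bigr)^2=\epsilon\Bigl(\kappa\|a\|^2+2\int\phi\,\mu_a-\cE(\phi)\Bigr).\qedhere
\]
\end{proof}

\begin{corollary}\label{cor:energy}
In the setting of Proposition \ref{prop:energy}, suppose that $\phi=a(y)$ on $B_y$ for every $y\in F$. Then
\[
\cE(\phi)\ge\frac{\|a\|^2}{|\kappa|+1}.
\]
\end{corollary}

\begin{proof}
We have $\int\phi\,\mu_a=\|a\|^2$. Apply the proposition to $t\phi$ with $t=|\kappa|+1$. Since $\kappa+2t\ge t$, it gives $t\|a\|^2\le t^2\cE(\phi)$.
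\end{proof}

\subsection{Test functions}

We now extend a function on $F$ to $Y(\CC)$ with controlled energy. For compact $X(\CC)$ this is the usual comparison of a covering with its graph, as in \cite{Br}. The punctures, where the ramification is unbounded, contribute little because points have capacity zero.

\begin{lemma}\label{lem:test}
For every $\delta>0$ there is $A>0$, depending only on $\delta$, $X(\CC)$, $B$ and $\Sigma$, with the following property. For every cover and every $a\colon F\to\RR$, there is a smooth compactly supported function $\phi$ on $Y(\CC)$ such that $\phi=a(y)$ on each $B_y$ and
\[
\cE(\phi)\le\delta\|a\|^2+A\,E(a).
\]
If $X$ is projective, this also holds with $\delta=0$.
\end{lemma}

\begin{proof}
Choose a smooth compactly supported $\chi\colon X(\CC)\to[0,1]$ with $\chi=1$ on $B$ and $\cE(\chi)\le\delta/2$. If $X$ is projective, take $\chi=1$. Otherwise, near a puncture with coordinate $z$, take $\chi=\eta(R^{-1}\log|z|^{-1})$, where $\eta$ is a fixed smooth function equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. Its energy is $O(1/R)$, so a large $R$ will do.

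Cover $\supp\chi$ by finitely many open discs $M_0,\dots,M_m$, with $\overline B\subset M_0$ and $M_k\cap B=\emptyset$ for $k\ge1$. Choose smooth functions $\theta_k\ge0$, compactly supported in $M_k$, whose sum is $1$ near $\supp\chi$. Choose a path from $P$ to each $M_k$, the constant path for $k=0$. None of these choices involves the cover.

The paths identify $f^{-1}(M_k)$ with $M_k\times F$. So $a$ defines a locally constant function $a_k$ on $f^{-1}(M_k)$. Put
\[
\phi=(\chi\circ f)\sum_k(\theta_k\circ f)\,a_k .
\]
It equals $a(y)$ on $B_y$. For $x\in X(\CC)$, let $\|\cdot\|_x$ be the $\ell^2$-norm on $f^{-1}(x)$. Then $\|a_k\|_x=\|a\|$ for $x\in M_k$.

For $x\in\supp\theta_k\cap\supp\theta_l$ we have $\|a_k-a_l\|_x=\|\gamma a-a\|$, where $\gamma\in\Gamma$ depends only on $k$, $l$ and the component of $M_k\cap M_l$ containing $x$. By compactness only finitely many $\gamma$ occur. So \eqref{eq:word} gives $\|a_k-a_l\|_x^2\le A_1E(a)$, with $A_1$ independent of the cover.

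Given $x\in\supp\chi$, pick $l$ with $\theta_l(x)>0$. As $\sum_k\nabla\theta_k=0$ at $x$, we have $\sum_ka_k\nabla\theta_k=\sum_k(a_k-a_l)\nabla\theta_k$ above $x$. Therefore
\[
\|\nabla\phi\|_x^2\le2|\nabla\chi(x)|^2\|a\|^2+2A_1E(a)\Bigl(\sum_k|\nabla\theta_k(x)|\Bigr)^2 .
\]
Integration over $X(\CC)$ gives the lemma.
\end{proof}

\section{The spectral gap}\label{s:gap}

\subsection{Statement of the theorem}

We return to schemes of arbitrary dimension.

\begin{theorem}\label{thm:gap}
Let $\cX$ be an arithmetic scheme over $\OO_K$ and let $P\in\cX(\OO_K)$. There is $c>0$ such that $E(a)\ge c\|a\|^2$ for every cover of $\cX$ and every arithmetic function $a$ of sum zero on its fibre.
\end{theorem}

\subsection{Reductions}

We may replace $K$ by a finite extension inside $\CC$. Indeed, covers pull back to covers with the same fibre, and arithmetic functions remain arithmetic.

\begin{lemma}\label{lem:curve}
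After a finite extension of $K$, there are a smooth geometrically connected curve $U$, a point $Q\in U(K)$ and a morphism $j\colon U\to X$ such that $j(Q)=P$ and $\pi_1^{\mathrm{top}}(U(\CC),Q)\to\Gamma$ is surjective. If $X$ is projective, so is $U$.
\end{lemma}

\begin{proof}
We may assume that $n=\dim X\ge2$. The blow-up $X'$ of $X$ at $P$ has the same topological fundamental group as $X$. Embed $X'$ in a projective space and let $U$ be its intersection with $n-1$ general hyperplanes. By Bertini's theorem and the Lefschetz theorem for smooth quasi-projective varieties \cite[Part II, \S1.2]{GM}, the curve $U$ is smooth and geometrically connected, and its fundamental group surjects onto that of $X'$. The exceptional divisor is projective of dimension $n-1$, so it meets $U$. Let $Q$ be a point of the intersection.
\end{proof}

\begin{lemma}\label{lem:surface}
It suffices to prove Theorem \ref{thm:gap} when $\cX$ is open in a regular projective arithmetic surface.
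\end{lemma}

\begin{proof}
Take $U,Q,j$ as in Lemma \ref{lem:curve}, and let $C$ be the smooth compactification of $U$. Let $\overline{\cX}$ be a proper $\OO_K$-scheme containing $\cX$ as an open subscheme, which exists by Nagata's theorem. Take the closure of the graph of $j$ in the product of $\overline{\cX}$ with a projective model of $C$, and resolve it. This gives a regular projective model $\cC$ of $C$ on which $j$ extends to $j\colon\cC\to\overline{\cX}$.

The point $Q$ extends to a section of $\cC$, and $j\circ Q=P$ by separatedness. So $Q$ is a section of $\cU=j^{-1}(\cX)$. The fundamental group of $\cU(\CC)$ surjects onto $\Gamma$. Hence a cover $\cY$ of $\cX$ pulls back to a cover of $\cU$, and the scheme above $Q$ is $f^{-1}(P)$. In particular the fibre and the arithmetic functions are unchanged. Finally, by \eqref{eq:word}, the energy of $a$ for a fixed finite generating set of $\pi_1^{\mathrm{top}}(\cU(\CC),Q)$ is at most a constant multiple of $E(a)$.
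\end{proof}

\subsection{Proof of the theorem}

By Lemma \ref{lem:surface} we are in the setting of \S\ref{s:energy}. The number $\kappa$ does not depend on the cover. Apply Lemma \ref{lem:test} with $\delta=1/(2|\kappa|+2)$, and apply Corollary \ref{cor:energy} to the resulting function $\phi$. We obtain
\[
2\delta\|a\|^2\le\cE(\phi)\le\delta\|a\|^2+A\,E(a).
\]
So the theorem holds with $c=\delta/A$.\qed

\section{Consequences for fundamental groups}\label{s:cons}

Let $c$ be the constant of Theorem \ref{thm:gap}. We begin with a connectedness statement for arbitrary covers.

\begin{corollary}\label{cor:cut}
Let $f$ be a cover of $\cX$, and let $T\subset F$ be the set of complex points of an open and closed subscheme of $f^{-1}(P)$. If $|T|\le|F|/2$, then
\[
\sum_{s\in\Sigma}|sT\,\triangle\,T|\ge\frac c2\,|T| .
\]
\end{corollary}

\begin{proof}
The function $a=1_T-|T|/|F|$ is arithmetic and has sum zero. The left side is $E(a)$, and $\|a\|^2=|T|(1-|T|/|F|)\ge|T|/2$.
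\end{proof}

\begin{corollary}\label{cor:tau}
Let $\cX$ be normal. Then $\Gamma$ surjects onto every finite quotient $G$ of $\Pi(\cX,P)$, and $\lambda(G)\ge c$ if $G\ne1$.
\end{corollary}

\begin{proof}
Let $\cY\to\cX$ be the corresponding connected \'etale $G$-torsor. The scheme $\cY$ is normal and connected, hence irreducible. Its generic fibre is therefore connected, and it is geometrically connected because it has a $K$-point. So $\cY$ is a cover, and its fibre is $G$ with $\Gamma$ acting transitively by translations. By Example \ref{ex:intro}(1), Theorem \ref{thm:gap} applies to all functions of sum zero on $G$.
\end{proof}

\begin{corollary}\label{cor:amenable}
Let $\cX$ be normal, and let $H$ be a profinite quotient of $\Pi(\cX,P)$. If the image $\overline\Gamma$ of $\Gamma$ in $H$ is amenable as a discrete group, then $H$ is finite.
\end{corollary}

\begin{proof}
By F\o lner's criterion there is a finite nonempty set $T\subset\overline\Gamma$ with $\sum_s|sT\,\triangle\,T|<\frac c2|T|$. If $H$ were infinite, it would have a finite quotient $G$ with $|G|\ge2|T|$ into which $T\cup\Sigma T$ injects. The image of $T$ would contradict Corollary \ref{cor:cut}.
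\end{proof}

\begin{example}\leavevmode
\begin{enumerate}
\item Virtually abelian groups are amenable. So every open subgroup of $\Pi(\cX,P)$ has finite abelianization, which is the finiteness property of \cite{KL,St} in the present setting.
\item Groups of subexponential growth are amenable. So the image of $\Gamma$ in any infinite quotient of $\Pi(\cX,P)$ has exponential growth.
\item Let $\cX$ be a normal proper surface over $\ZZ$ with a section, with $X$ of genus at least $2$. Brooks \cite{Br} showed that, in a family of finite Galois covers of a compact manifold, the first Laplace eigenvalue stays away from zero if and only if the Cayley graphs are uniformly expanding. So the hyperbolic surfaces $\cY(\CC)$, for all connected finite \'etale $\cY\to\cX$, have first eigenvalue bounded below by a positive constant. (For a cover which is not Galois, pull eigenfunctions back to the Galois closure.) This analogue of Selberg's theorem on congruence covers applies to the infinite towers of \cite{Ch,KP}.
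\end{enumerate}
\end{example}

\section{Covers with a split rational point}\label{s:rational}

In this section the cover is given only over $K$, and may be wildly ramified along the closed fibres of any model. We separate the points above $P$ by blowing up, and keep track of the effect on $\kappa$.

\begin{theorem}\label{thm:rational}
Let $X$ be a smooth projective geometrically connected variety over $K$ and let $P\in X(K)$. There is $c>0$ with the following property. If $Y\to X$ is a connected finite \'etale Galois cover with group $G\ne1$ in which $P$ splits completely, then $\lambda(G)\ge c/\log|G|$.
\end{theorem}

Such a $Y$ is geometrically connected, since it has a $K$-point. By Lemma \ref{lem:curve} and \eqref{eq:word} we may assume that $X$ is a curve. Fix a regular projective model $\cC$ of $X$, and put $d=|G|$.

\subsection{Separating the sections}

For each place $v$ of $K$ dividing $d$, of residue characteristic $p$, we blow up $\operatorname{ord}_v(p^2d)$ times in succession the point where the section $P$ meets the fibre over $v$. Let $\cC'$ be the resulting regular model and $P'$ the strict transform of $P$.

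The next lemma is a bound of Dwork--Robba type \cite{DR} for radii of convergence. The estimate for the different in its proof is due to Lenstra \cite[Proposition 4.1.1]{Ja}.

\begin{lemma}\label{lem:separate}
In the normalization of $\cC'$ in $K(Y)$, the inverse image of $P'$ is a disjoint union of $d$ sections.
\end{lemma}

\begin{proof}
Since $P$ splits in $Y$, it suffices to show that the normalization is \'etale above each closed point of $P'$. Let $v$ be a finite place, with residue characteristic $p$ and uniformizer $\varpi$, and let $\OO_v$ be the completed ring of integers. Let $R$ be the local ring of $\cC$ at the point of $P$ over $v$. The surface $\cC$ is smooth there.

Suppose first that $p\nmid d$. The cover is \'etale over $R[1/\varpi]$ and tame along $\varpi=0$. By Abhyankar's lemma \cite[XIII, \S5]{SGA}, over the strict henselization $R^{\mathrm{sh}}$ the normalization is a product of rings $R^{\mathrm{sh}}[\varpi^{1/e}]$. As the fibre over $P$ is split, each $e$ equals $1$.

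Suppose now that $p\mid d$. Let $t\in R$ generate the ideal of $P$. The derivation $\partial=d/dt$ preserves $R$ and extends uniquely to $K(Y)$. Let $S$ be the integral closure of $R$ in $K(Y)$. We claim that
\begin{equation}\label{eq:derivation}
pd\,\partial(S)\subset S .
\end{equation}
As $S$ is normal, this can be checked at the primes $\mathfrak q$ of height one. If $p\notin\mathfrak q$, then $S_{\mathfrak q}$ is \'etale over $R$ and is preserved by $\partial$.

If $p\in\mathfrak q$, let $\mathfrak D$ be the different of $S_{\mathfrak q}$ over $R_{(\varpi)}$. The degree $n$ of the completed extension divides $d$. The element $1/(pd)$ has trace $n/(pd)$, which is not integral. So $1/(pd)\notin\mathfrak D^{-1}$, and hence $pd\in\mathfrak D$. Both rings are regular, so $S_{\mathfrak q}$ is a localization of a ring $R_{(\varpi)}[y_1,\dots,y_m]/(h_1,\dots,h_m)$. By Tate's formula \cite[Appendix]{MR}, the ideal $\mathfrak D$ is generated by the Jacobian determinant $J$ of the $h_i$. Applying $\partial$ to the equations $h_i=0$ and using Cramer's rule, we get $J\,\partial y_i\in S_{\mathfrak q}$ for all $i$. So $J\partial$ preserves $S_{\mathfrak q}$, and \eqref{eq:derivation} follows.

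The completed local ring of $\cC'$ at the point of $P'$ over $v$ is $\wh R'=\OO_v[[t']]$, where $t=p^2d\,t'$. Let $Q\in Y(K)$ lie above $P$. Evaluation at $Q$ maps $S$ into $\OO_v$. The Taylor expansion of $s\in S$ at $Q$ is
\[
\sum_{k\ge0}(\partial^ks)(Q)\frac{t^k}{k!}=\sum_{k\ge0}\bigl((pd\,\partial)^ks\bigr)(Q)\,\frac{p^k}{k!}\,t'^k ,
\]
and this lies in $\wh R'$ by \eqref{eq:derivation}. The $d$ points $Q$ thus give $d$ distinct $K(X)$-embeddings of $K(Y)$ into $\Frac\wh R'$. For excellent rings, normalization commutes with completion. So the normalization becomes a product of $d$ copies of $\wh R'$ after completion, and it is \'etale.
\end{proof}

\subsection{Proof of Theorem \ref{thm:rational}}

Fix $\wh P=(P,g)$ on $\cC$ as in Notation \ref{not:green}, and use the same function $g$ on $\cC'$. Each blow-up above $v$ lowers the self-intersection of the section by $\log\mathrm Nv$. Hence
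\[
0\le\wh P^2-(P',g)^2=\sum_{v\mid d}\operatorname{ord}_v(p^2d)\log\mathrm Nv\le3[K:\QQ]\log d .
\]
The constant $\kappa'$ attached to $\cC'$ therefore satisfies $|\kappa'|+1\le A_2\log d$, with $A_2$ independent of $Y$. By Lemma \ref{lem:separate}, every function on the fibre is arithmetic for the normalization of $\cC'$. For $a$ of sum zero, Corollary \ref{cor:energy} and Lemma \ref{lem:test} with $\delta=0$ give
\[
\frac{\|a\|^2}{A_2\log d}\le A\,E(a).
\]
The constant $A$ depends only on the complex data, which do not change when $\cC$ is replaced by $\cC'$.\qed

\begin{remark}
By the inequality of Alon and Milman \cite{AM}, Theorem \ref{thm:rational} bounds the diameter $D$ of the Cayley graph of $G$ by $O((\log|G|)^{3/2})$. If $G$ is abelian then $|G|\le(2D+1)^{|\Sigma|}$, so $|G|$ is bounded. This recovers the Katz--Lang theorem for pointed smooth projective varieties over number fields.
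\end{remark}

\section{A finiteness criterion}\label{s:finite}

In this section $K=\QQ$, and $\cX$ is a regular arithmetic surface with a section $P$, such that $X(\CC)$ is uniformized by $u\colon(\DD,0)\to(X(\CC),P)$. Recall the invariants \eqref{eq:rho}.

\subsection{The criterion}

\begin{theorem}\label{thm:finite}
If $\kappa_P+\rho_P>0$, then $\pi_1(\cX)$ is finite.
\end{theorem}

\begin{proof}
By compactification and resolution, $\cX$ is open in a regular projective surface, so \S\ref{s:energy} applies.

\textbf{Step 1.} We choose the Green function. Take $r>0$ such that $u$ is injective on a neighbourhood of $\{|z|\le r\}$, and identify $B$ with $\{|z|<r\}$. Let $\mu$ be a smooth radial probability measure with compact support in $B$. Let $h$ be the function on $\overline\DD$ that vanishes on the boundary and satisfies $\frac1{2\pi}\Delta h=-\mu$. Then $h=\log|z|^{-1}$ outside a compact subset of $B$, and $h(0)=\int\log|z|^{-1}\mu$.

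The function $g=\log|z|^{-1}-h$ defines an arithmetic divisor $\wh P$ with curvature $\mu$. It is invariant under complex conjugation because it is radial. We have $\adeg(\OO(\wh P)|P)=\kappa_P-h(0)$, so \eqref{eq:pairing} gives
\begin{equation}\label{eq:kappa}
\kappa=\wh P^2=\kappa_P-h(0)+\int g\,\mu=\kappa_P-\int h\,\mu .
\end{equation}

\textbf{Step 2.} We construct a test function on $\DD$. By hypothesis there is a finitely supported $b\ge0$ on $\Gamma$ with $\sum b_\gamma^2=1$ and
\[
\kappa_P+\sum_{\gamma\ne\delta}b_\gamma b_\delta\log|\gamma^{-1}\delta(0)|^{-1}>0 .
\]
Put $\psi=\sum b_\gamma\,h\circ\gamma^{-1}$ and $\nu=\sum b_\gamma\,\gamma_*\mu$. Green's formula gives $\cE(\psi)=\int\psi\,\nu$. For $\gamma\ne\delta$, the function $h\circ\gamma^{-1}\delta$ equals $\log|\gamma^{-1}\delta(z)|^{-1}$ on $B$ and is harmonic there. By the mean value property,
\[
\int\psi\,\nu=\int h\,\mu+\sum_{\gamma\ne\delta}b_\gamma b_\delta\log|\gamma^{-1}\delta(0)|^{-1}.
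\]
Together with \eqref{eq:kappa}, this yields
\begin{equation}\label{eq:positive}
\kappa+2\int\psi\,\nu-\cE(\psi)>0 .
\end{equation}
Replace $\psi$ by $\max(\psi-\eta,0)$ for a small $\eta>0$. Then \eqref{eq:positive} still holds, and $\psi$ is nonnegative, Lipschitz and compactly supported. Let $T\subset\DD$ be a compact set containing $\supp\psi$ and the discs $\gamma B$ with $b_\gamma\ne0$. Let $m$ be the finite number of $\gamma\in\Gamma$ with $\gamma T\cap T\ne\emptyset$.

\textbf{Step 3.} We show that every finite quotient $G$ of $\pi_1(\cX)$ has order at most $m$. As in the proof of Corollary \ref{cor:tau}, it defines a cover on whose fibre all functions are arithmetic. Write $G=\Gamma/\Lambda$, so that $Y(\CC)=\Lambda\backslash\DD$ and $F=\Lambda\backslash\Gamma$. Define
\[
a_0(\Lambda\gamma)=\Bigl(\sum_{n\in\Lambda}b_{n\gamma}^2\Bigr)^{1/2},\qquad
\phi_0(\Lambda z)=\Bigl(\sum_{n\in\Lambda}\psi(nz)^2\Bigr)^{1/2}.
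\]
Then $\|a_0\|=1$, and $\phi_0$ is Lipschitz with compact support. By the Cauchy--Schwarz inequality,
\[
|\nabla\phi_0|^2\le\sum_{n}|\nabla(\psi\circ n)|^2\ \text{ almost everywhere},\qquad a_0(\Lambda\gamma)\,\phi_0(\Lambda\gamma z)\ge\sum_nb_{n\gamma}\psi(n\gamma z).
\]
Since $\mu\ge0$, we get $\cE(\phi_0)\le\cE(\psi)$ and $\int\phi_0\,\mu_{a_0}\ge\int\psi\,\nu$. By \eqref{eq:positive}, the number
\[
q=\kappa\|a_0\|^2+2\int\phi_0\,\mu_{a_0}-\cE(\phi_0)
\]
is positive.

If $|G|>m$, some deck transformation $\tau$ of $Y(\CC)$ moves the image of $T$ off itself. Put $a=a_0-a_0\circ\tau$ and $\phi=\phi_0-\phi_0\circ\tau$. Then $a$ has sum zero, and by disjointness of supports
\[
\kappa\|a\|^2+2\int\phi\,\mu_a-\cE(\phi)=2q>0 .
\]
This contradicts Proposition \ref{prop:energy}.
\end{proof}

\subsection{An example}

\begin{example}\label{ex:30}
Let $\cX_N=\Spec\ZZ[x,(1-N^2x^2)^{-1}]$ for an integer $N\ge1$, and let $P$ be the section $x=0$. We claim that $\pi_1(\cX_N)$ is finite for $N\le30$.

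The upper half plane uniformizes $\cX_N(\CC)$ through $x=(2\boldsymbol\lambda(\tau)-1)/N$, where $\boldsymbol\lambda$ is Legendre's modular function, and $\tau=i$ maps to $P$. The classical value of $\boldsymbol\lambda'(i)$, expressed with Euler's gamma function, gives
\[
e^{\kappa_P}=\frac{4|\boldsymbol\lambda'(i)|}N=\frac{\Gamma(1/4)^4}{4\pi^2N}=\frac{4.376\ldots}N .
\]
The deck group is free on the matrices $\left(\begin{smallmatrix}1&2\\0&1\end{smallmatrix}\right)$ and $\left(\begin{smallmatrix}1&0\\2&1\end{smallmatrix}\right)$. If $n(\gamma)$ is the sum of the squares of the entries of $\gamma\ne1$, then in the disc model
\[
\log|\gamma(0)|^{-1}=\frac12\log\frac{n(\gamma)+2}{n(\gamma)-2}.
\]
The four words of length one have $n=6$. Of the twelve reduced words of length two, eight have $n=18$ and four have $n=34$.

Let $b_\gamma=3^{-|\gamma|/2}$ when the word length $|\gamma|$ is at most $L$, and $b_\gamma=0$ otherwise. Sorting $\gamma$ by the number of letters cancelled in $\gamma\delta$, we find that as $L\to\infty$ the ratio $\sum_\gamma b_\gamma b_{\gamma\delta}/\sum_\gamma b_\gamma^2$ tends to
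\[
\tfrac14\cdot3^{1/2}+\tfrac34\cdot3^{-1/2}=\tfrac{\sqrt3}2\quad(|\delta|=1),\qquad
\tfrac1{12}\cdot3+\tfrac16+\tfrac34\cdot\tfrac13=\tfrac23\quad(|\delta|=2).
\]
All other terms in \eqref{eq:rho} are nonnegative. Therefore
\[
\rho_P\ge\sqrt3\log2+\tfrac23\bigl(4\log\tfrac54+2\log\tfrac98\bigr)>1.95 .
\]
For $N\le30$ we have $\kappa_P>-1.93$, so Theorem \ref{thm:finite} applies.
\end{example}

\end{document}
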